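\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\acts}{\curvearrowright}
\newcommand{\cu}{\subseteq}
\newcommand{\mc}{\mathcal}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Fixed cubes for higher-rank lattices acting on median algebras}
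\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a lattice in a higher-rank simple group over a local field has a finite orbit on every median algebra whose intervals have finite rank. No invariant metric or measure is needed, and the result contains both property FW and non-left-orderability for these lattices. For median algebras of finite rank, we reach the same conclusion for irreducible lattices in higher-rank real semisimple groups. We also prove that finite rank is equivalent to the existence of an equivariant linearisation in a Banach space of nontrivial type.
\end{abstract}

\maketitle

\section{Introduction.}

A \emph{median algebra} is a set $M$ with a symmetric ternary operation $m$ such that
\[m(x,x,y)=x,\qquad m(m(x,y,z),y,w)=m(x,y,m(z,y,w)).\]
The \emph{interval} $I(x,y)$ is the subalgebra $\{z\mid m(x,y,z)=z\}$. The \emph{rank} $\rk M$ is the supremum of the dimensions of the cubes $\{0,1\}^k$ that embed in $M$ as subalgebras.

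Totally ordered sets, $\Lambda$--trees and dendrites have rank at most $1$. Further examples of finite rank are provided by finite products of these, by finite-dimensional ${\rm CAT}(0)$ cube complexes, and by asymptotic cones of mapping class groups \cite{Bow}. We will mostly work in the larger class of median algebras with \emph{finite-rank intervals}, where no uniform bound on the ranks is imposed. It contains the vertex set of every ${\rm CAT}(0)$ cube complex, as well as the space of finitely supported real functions on any set.

Higher-rank lattices are known to be rigid with respect to actions that preserve a median \emph{metric}. Property (T) forces bounded orbits \cite{NR,CDH}, and irreducible lattices without property (T) were treated, in finite rank, in \cite{CFI,Fio1}. These results rest on an invariant measure on the set of walls, which a general action by automorphisms does not have.

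Without a metric, even the case $M=\R$ was open for a long time: it amounts to the non-left-orderability of lattices, proved by Deroin and Hurtado \cite{DH} (see \cite{Wit} for an earlier special case and \cite{WM} for $p$--adic lattices). Dendrites were handled by Duchesne and Monod \cite{DM} and by Shi and Xu \cite{SX}. Beyond rank $1$, Fioravanti constructed convex cores for arbitrary actions \cite{Fio2}, and the dynamics of compact median algebras was studied in \cite{BT,Meg}. We are not aware of an earlier fixed point theorem for lattices in this setting, even in rank $2$.

\medskip
Our first aim is to prove such a theorem. By a \emph{higher-rank simple group} we mean a connected simple Lie group of real rank $\geq2$, or the group of rational points of a connected almost simple algebraic group of rank $\geq2$ over a local field.

\begin{corintro}\label{A}
Let $\G$ be a lattice in a finite product of higher-rank simple groups. Let $M$ be a nonempty median algebra with finite-rank intervals. Then every action $\G\acts M$ by automorphisms has a finite orbit, and it leaves invariant a subalgebra isomorphic to $\{0,1\}^k$ for some $k\geq0$.
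\end{corintro}

Some hypothesis on $M$ is needed, since an infinite group has no finite orbits on the free median algebra generated by its elements.

The next consequence can be stated without medians. The \emph{width} of a poset is the supremum of the sizes of its antichains.

\begin{corintro}\label{B}
Let $\G$ be as in Corollary~\ref{A}, acting by automorphisms on a poset $\Om$. Let $A\cu\Om$ be a down-set such that $A\triangle gA$ has finite width for each $g\in\G$. Then some finite union of finite intersections of translates of $A$ is $\G$--invariant.
\end{corintro}

When $\Om$ is an antichain, this is property FW: commensurated subsets are at finite distance from invariant ones. When $\Om$ is a chain, it says that the action is trivial. Our proof does not use \cite{DH,WM}, so it includes a short new proof that these lattices are not left-orderable.

\medskip
{\bf Statement of the general results.}
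The only feature of lattices used for Corollary~\ref{A} is de la Salle's version of Lafforgue's strong property (T) \cite{Laf,dlS}. The following weak form suffices.

\begin{defn}\label{star}
Let $\G$ be a finitely generated group with word length $|\cdot|$.
\begin{enumerate}
\item A \emph{two-step representation} consists of Banach spaces $X_0,X_2$, a Hilbert space $X_1$, and maps $\pi_i\colon\G\to B(X_i,X_{i+1})$ such that $\pi_1(g)\pi_0(g')$ depends only on $gg'$. We denote this operator by $\pi(gg')$.
\item The group $\G$ has \emph{property $(\ast)$} if there are $s>0$ and finitely supported probability measures $m_n$ on $\G$ as follows. Whenever $\sup_{g,i}e^{-s|g|}\|\pi_i(g)\|<\infty$, the operators $\sum_{g'}m_n(g')\pi(gg')$ converge in norm for each $g\in\G$, and the limit does not depend on $g$.
\end{enumerate}
\end{defn}

All lattices in Corollary~\ref{A} have property $(\ast)$, by \cite[Theorem~1.3]{dlS}. Our main result is:

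\begin{thmintro}\label{C}
If $\G$ has property $(\ast)$, then every action of $\G$ on a nonempty median algebra with finite-rank intervals has a finite orbit.
\end{thmintro}

The key point is that the incidence relation between points and halfspaces factors through a Hilbert space, at a cost that is polynomial in word length. This replaces the missing measure on walls.

Theorem~\ref{C} says nothing about lattices such as ${\rm SL}_2(\Z[\sqrt2])$. We treat these by a different argument, which does rely on \cite{DH} and which needs a global bound on the rank.

\begin{thmintro}\label{D}
Let $G$ be a connected semisimple Lie group with finite centre, no compact factors and real rank $\geq2$. Let $\G\leq G$ be an irreducible lattice. Then every action of $\G$ on a nonempty finite-rank median algebra has a finite orbit.
\end{thmintro}

Finally, median metric spaces embed equivariantly in $L^1$ spaces, and this is the source of their connection with property (T) \cite{CDH}. We obtain a counterpart for median algebras.

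\begin{defn}
A \emph{linearisation} of $M$ is a map $\iota\colon M\to X$ with bounded image, where $X$ is a real Banach space, together with uniformly Lipschitz affine maps $\lambda_{\h}\colon X\to\R$ such that $\lambda_{\h}\circ\iota=\one_{\h}$ for every halfspace $\h\cu M$.
\end{defn}

Following \cite{Fio2}, we call an action \emph{essential} if each halfspace properly contains one of its translates.

\begin{thmintro}\label{E}
For a median algebra $M$ with at least two points, the following are equivalent:
\begin{enumerate}
\item $M$ has finite rank;
\item $M$ has a linearisation in a Banach space of nontrivial type;
\item $M$ has a linearisation $\iota\colon M\to X$ that is equivariant for an affine isometric action $\aut M\acts X$, where every $k$--dimensional subspace of $X$ is within Banach--Mazur distance $O((\log 2k)^6)$ of Euclidean space.
\end{enumerate}
In (3), we can further arrange that no group acting essentially on $M$ fixes a point of $X$.
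\end{thmintro}

The space in (3) has type $p$ and cotype $q$ for all $p<2<q$. It cannot be reflexive in the presence of an essential action, as there would be bounded orbits and no fixed point. Its construction is modelled on the spaces of sequences of bounded variation of Pisier and Xu \cite{PX}, which correspond to totally ordered $M$. The extension to all ranks uses Tomon's recent theorem on cross-free families \cite{Tom}. Theorem~\ref{E} should be compared with Megrelishvili's representations of compact finite-rank median algebras on Banach spaces not containing $\ell^1$ \cite{Meg}.

\medskip
{\bf Paper Outline.} Section~\ref{prelims} fixes notation and draws two consequences from the theory of convex cores. Theorem~\ref{C} and Corollaries~\ref{A} and~\ref{B} are proved in Section~\ref{main}, Theorem~\ref{D} in Section~\ref{products}, and Theorem~\ref{E} in Section~\ref{banach}. These three sections can be read independently.

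\section{Preliminaries.}\label{prelims}

\subsection{Halfspaces and rank.}

A subset $C\cu M$ is \emph{convex} if it contains $I(x,y)$ whenever $x,y\in C$. A \emph{halfspace} is a subset $\h$ such that $\h$ and $\h^*=M\setminus\h$ are both nonempty and convex. We write $\HH(M)$ for the set of halfspaces and
\[\HH(A|B):=\{\h\in\HH(M)\mid A\cap\h=\emptyset,\ B\cu\h\}.\]
Halfspaces $\h,\kk$ are \emph{transverse} if each of $\h,\h^*$ meets each of $\kk,\kk^*$.

We use the following standard facts without further mention (see \cite{Rol}, \cite[Section~6]{Bow} and \cite[Section~2]{Fio2}).
\begin{itemize}
\item Distinct points are separated by a halfspace.
\item (Helly) Finitely many pairwise-intersecting convex sets have a common point.
\item The rank of $M$ is the supremum of the sizes of sets of pairwise-transverse halfspaces.
\item If $C$ is convex, restriction identifies the halfspaces of $M$ that separate two points of $C$ with the halfspaces of $C$. This preserves inclusion and transversality.
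\item Every halfspace of a finite product is the preimage of a halfspace of a factor.
\item An action with a finite orbit leaves invariant a subalgebra isomorphic to $\{0,1\}^k$.
\end{itemize}
We also use Dilworth's theorem that a poset of width $r<\infty$ is a union of $r$ chains.

\begin{rmk}\label{width}
Let $w(x,y)$ be the width of $\HH(x|y)$, ordered by inclusion. Incomparable elements of $\HH(x|y)$ are transverse, so $w(x,y)\leq\rk I(x,y)$. Since $\HH(x|z)\cu\HH(x|y)\cup\HH(y|z)$, we have $w(x,z)\leq w(x,y)+w(y,z)$.
\end{rmk}

\subsection{Essential actions.}

We will need the following result of Fioravanti. It is \cite[Theorem~C(2)]{Fio2}, combined with the remark on wall inversions in Subsection~3.3 of that paper.

\begin{thm}\label{core}
Let a finitely generated group $\G$ act on a nonempty finite-rank median algebra. Then some finite-index subgroup of $\G$ preserves a nonempty convex subset and acts essentially on it.
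\end{thm}

\begin{lem}\label{reduction}
If a finitely generated group $\G$ acts without finite orbits on a nonempty finite-rank median algebra, then $\G$ acts essentially on a finite-rank median algebra with at least two points.
\end{lem}
\begin{proof}
Let $\G_0\acts C$ be given by Theorem~\ref{core}. As there are no finite orbits, $C$ is not a point. For each coset $i=\gamma\G_0$, set $C_i=\gamma C$. Then $\G$ acts on the finite product $\prod_iC_i$ by $(gx)_{gi}=gx_i$. Every halfspace of the product comes from a factor $C_i$, and the stabiliser of $i$ acts essentially on $C_i$.
\end{proof}

\begin{lem}\label{escape}
Let $\G\acts M$ be essential and let $F\cu M$ be finite. Then every halfspace has a translate disjoint from $F$.
\end{lem}
\begin{proof}
Suppose that the $\G$--invariant set $\mc{K}$ of halfspaces meeting all translates of $F$ is nonempty. As $F$ is finite, the intersection of a chain in $\mc{K}$ still meets all translates of $F$. This intersection is convex, and its complement is an ascending union of nonempty convex sets, so it lies in $\mc{K}$. By Zorn's lemma, $\mc{K}$ has a minimal element. This contradicts essentiality.
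\end{proof}

\section{Median algebras with finite-rank intervals.}\label{main}

\subsection{Factorising halfspaces.}

For a finite real matrix $A$, let $\gamma_2(A)$ be the least $\gamma$ such that $A_{ij}=\langle\xi_i,\eta_j\rangle$ for vectors in a Hilbert space with $\|\xi_i\|\leq1$ and $\|\eta_j\|\leq\gamma$. We use the dual formula \cite[Theorem~9]{LSS}:
\begin{equation}\label{dual}
\gamma_2(A)=\max_{\|u\|_2=\|v\|_2=1}\|D_uAD_v\|_{\rm tr},
\end{equation}
where $D_u,D_v$ are the diagonal matrices with entries $u,v$ and $\|\cdot\|_{\rm tr}$ is the trace norm.

The next proof combines a weighted form of Lomonosov's count of cross-free families (see \cite{Tom} for its history) with a chaining argument familiar from discrepancy theory (cf.\ \cite{MNT}). For a single chain of sets, a logarithmic bound is the classical estimate on triangular truncation \cite{KP}.

\begin{lem}\label{gamma2}
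Let $J,w\geq1$ be integers. Let $\mc{S}$ be a family of subsets of a set $F$ with $|F|\leq2^J$. Suppose that, for each $x\in F$, the poset $\{S\in\mc{S}\mid x\in S\}$ has width $\leq w$. Then the incidence matrix $A=(\one_S(x))_{S,x}$ satisfies $\gamma_2(A)\leq5\sqrt{w}\,(J+1)^{3/2}$.
\end{lem}
\begin{proof}
Fix unit vectors $u,v$. Define a probability measure on $F$ by $q(x)=v_x^2$, and measure distances between subsets by $q(S\triangle S')$. For $0\leq j\leq J$, let $\mc{S}_j\cu\mc{S}\cup\{\emptyset\}$ be a maximal family that contains $\emptyset$ and has pairwise distances $>2^{-j}$. In particular, $\mc{S}_0=\{\emptyset\}$.

For $1\leq i<2^j$, consider the sets $S\in\mc{S}_j$ with $i2^{-j}<q(S)\leq(i+1)2^{-j}$. No two of them are nested, so each point lies in at most $w$ of them, and their measures add up to at most $w$. Hence there are at most $w2^j/i$ such sets. Summing over $i$, we see that $\mc{S}_j$ has at most $w2^j(j+1)$ nonempty members.

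Let $A_j$ be obtained from $A$ by replacing each row with a nearest member of $\mc{S}_j$. Then $A_0=0$ and
\[{\rm rank}\,A_j\leq w2^j(j+1),\qquad\|D_u(A-A_j)D_v\|_{\rm HS}\leq2^{-j/2}.\]
Every matrix $B$ satisfies $\|B\|_{\rm tr}\leq\sqrt{{\rm rank}\,B}\,\|B\|_{\rm HS}$. Thus:
\[\|D_u(A_j-A_{j-1})D_v\|_{\rm tr}\leq\sqrt{2w2^j(j+1)}\cdot(1+\sqrt2)2^{-j/2}\leq4\sqrt{w(j+1)}.\]
As $A-A_J$ has at most $2^J$ columns, we also have $\|D_u(A-A_J)D_v\|_{\rm tr}\leq1$. Add up these estimates and apply~\eqref{dual}.
\end{proof}

\begin{prop}\label{factorisation}
Let a finitely generated group $\G$ act on a median algebra $M$ with finite-rank intervals, and let $o\in M$. There exist a Hilbert space $H$, a constant $C$, and maps $\xi\colon\HH(M)\to H$ and $\eta\colon\G\to H$ such that:
\[\langle\xi(\h),\eta(g)\rangle=\one_{\h}(go),\qquad\|\xi(\h)\|\leq2,\qquad\|\eta(g)\|\leq C(1+|g|)^3.\]
\end{prop}
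\begin{proof}
Set $F_n=\{go\mid|g|\leq n\}$. By Remark~\ref{width}, there is an integer $c$ such that $w(o,x)\leq c(n+1)$ for all $x\in F_n$, and $|F_n|\leq2^{c(n+1)}$. Apply Lemma~\ref{gamma2} to the sets $\h\cap F_n$ with $o\notin\h$. We obtain vectors in a Hilbert space $H_n$ such that, for $o\notin\h$ and $x\in F_n$:
\[\langle\xi_n(\h),\eta_n(x)\rangle=\one_{\h}(x),\qquad\|\xi_n(\h)\|\leq1,\qquad\|\eta_n(x)\|\leq C'(n+1)^2.\]
Let $H=\R e\oplus\bigoplus_{n\geq0}H_n$, where $e$ is a unit vector. Set $\eta(g)=e+(n+1)\eta_n(go)$, where $n=|g|$. For $o\notin\h$, set
\[\xi(\h)=\sum_{n\geq0}\frac{\xi_n(\h)}{n+1},\qquad\xi(\h^*)=e-\xi(\h).\]
These maps have the required properties, since $1+\pi^2/6<4$.
\end{proof}

\subsection{Steady measures.}

\begin{defn}
Given an action $\G\acts M$, a finitely supported probability measure $\nu$ on $M$ is \emph{steady} if $|\nu(g\h)-\nu(\h)|<1/2$ for all $g\in\G$ and $\h\in\HH(M)$.
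\end{defn}

\begin{lem}\label{steady exists}
If $\G$ has property $(\ast)$ and $M\neq\emptyset$ has finite-rank intervals, then every action $\G\acts M$ admits a steady measure.
\end{lem}
\begin{proof}
Take $o,H,\xi,\eta$ as in Proposition~\ref{factorisation}. Set $X_0=\R$, $X_1=H$ and $X_2=\ell^\infty(\HH(M))$, and define
\[\pi_0(g)t=t\,\eta(g),\qquad(\pi_1(g)v)(\h)=\langle\xi(g^{-1}\h),v\rangle.\]
Then $\pi_1(g)\pi_0(g')$ sends $1$ to the function $\h\mapsto\one_{\h}(gg'o)$. So this is a two-step representation, and its norms grow polynomially.

Let $\nu_n$ be the push-forward of $m_n$ under $g\mapsto go$. By property $(\ast)$, the functions $\h\mapsto\nu_n(g^{-1}\h)$ converge uniformly on $\HH(M)$ to a function $\Phi$ that does not depend on $g$. It follows that $\Phi$ is $\G$--invariant. Any $\nu_n$ with $\sup_{\h}|\nu_n(\h)-\Phi(\h)|<1/4$ is steady.
\end{proof}

\begin{lem}\label{steady rank}
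If $M$ has finite-rank intervals and $\G\acts M$ admits a steady measure $\nu$, then $M$ contains a nonempty, $\G$--invariant, convex subset of finite rank.
\end{lem}
\begin{proof}
Let $T$ be the support of $\nu$. The subsets of $T$ of measure $>1/2$ pairwise intersect. By Helly's lemma, their convex hulls share a point $p$. Thus $p$ lies in all halfspaces of measure $>1/2$, and every halfspace containing $p$ has measure $\geq1/2$. By steadiness, every halfspace that meets the orbit $\G\cdot p$ has positive measure.

Let $C$ be the convex hull of $\G\cdot p$. If a halfspace separates two points of $C$, then it and its complement both meet $\G\cdot p$, hence they both meet $T$. So it lies in $\HH(x|y)$ for some $x,y\in T$. We conclude that $\rk C\leq\sum_{x,y\in T}w(x,y)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Suppose that $\G\acts M$ has no finite orbits. By Lemmas~\ref{steady exists} and~\ref{steady rank}, we can assume that $M$ has finite rank. By Lemma~\ref{reduction}, we can then replace it with an essential action on a finite-rank median algebra that has a halfspace $\h$.

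Apply Lemma~\ref{steady exists} a second time, obtaining a steady measure $\nu$ for the new action. By Lemma~\ref{escape}, some translate of $\h$ has measure zero, so $\nu(\h)<1/2$. For the same reason $\nu(\h^*)<1/2$, which is absurd.
\end{proof}

Together with \cite[Theorem~1.3]{dlS}, this proves Corollary~\ref{A}.

\begin{proof}[Proof of Corollary~\ref{B}]
Let $M$ be the lattice of subsets of $\Om$ generated by the translates of $A$. It is a median algebra, with $m(B,C,D)$ the set of points lying in at least two of $B,C,D$.

Consider $B,C\in M$. The set $B\triangle C$ is covered by finitely many sets $A\triangle gA$, so it is a union of finitely many chains $L_1,\dots,L_k$. Each $D\in I(B,C)$ is a down-set with $B\cap C\cu D\cu B\cup C$. Hence $D\mapsto(D\cap L_i)_i$ embeds $I(B,C)$ in a product of $k$ totally ordered sets, and $\rk I(B,C)\leq k$. By Corollary~\ref{A}, there is a finite orbit in $M$. Its intersection is the required invariant set.
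\end{proof}

\section{Irreducible lattices.}\label{products}

Throughout this section, $\G\leq G$ are as in Theorem~\ref{D} and $P\leq G$ is a minimal parabolic subgroup. We equip $G/P$ with the Lebesgue measure class. The group $\G$ is finitely generated, and the following hold for $\G$ and all its finite-index subgroups.
\begin{enumerate}
\item[(F1)] \emph{Every order-preserving action on a totally ordered set is trivial.} This is the main theorem of \cite{DH}, combined with Margulis' normal subgroup theorem.
\item[(F2)] \emph{Every quasimorphism $\G\to\R$ is bounded} \cite{BM}.
\item[(F3)] \emph{For every compact metrisable $\G$--space $Y$, there is a measurable equivariant map from $G/P$ to ${\rm Prob}(Y)$} \cite[Section~4.3]{Zim}.
\item[(F4)] \emph{If $A\cu G/P$ is measurable and neither null nor conull, then there is a set $B\cu G/P$, neither null nor conull, such that every $G$--translate of $B$ is a limit in measure of $\G$--translates of $A$.}
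\end{enumerate}
The last statement is the lemma behind Margulis' factor theorem; see \cite[Chapter~IV, \S2]{Mar} or \cite[Sections~8.2--8.3]{Zim}. There, $B$ is a cylinder over the slice of $A$ along a generic fibre of $G/P\to G/P'$, where $P'\supsetneq P$ is a proper parabolic subgroup. In rank $\geq2$ these subgroups generate $G$, so $P'$ can be chosen so that a positive proportion of the slices is neither null nor conull.

\subsection{Posets of finite width.}

An \emph{ideal} of a poset is a nonempty down-set that is directed upwards. An ideal covered by finitely many down-sets is contained in one of them.

\begin{lem}\label{posets}
If $\G$ acts on a poset of finite width, then all orbits are finite.
\end{lem}
\begin{proof}
Suppose not. Among all transitive actions of finite-index subgroups $\Lambda\leq\G$ on infinite posets $\Om$, choose one for which the width $r$ is minimal. Since $\Om$ is not an antichain and the action is transitive, $\Om$ has no maximal elements.

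\smallskip
{\bf Claim~1:} \emph{$\Om$ is directed upwards.}

\smallskip\noindent
\emph{Proof of Claim~1.} Being a union of $r$ chains, $\Om$ has finitely many maximal ideals $I_1,\dots,I_k$, and these cover it. The sets $\Om_i=I_i\setminus\bigcup_{j\neq i}I_j$ are nonempty, and elements of distinct $\Om_i$ are incomparable. If $k\geq2$, then $\Om_1$ has width $<r$. It is preserved by a finite-index subgroup of $\Lambda$, whose orbits are infinite. This contradicts the choice of $r$.
\hfill$\blacksquare$

\smallskip
{\bf Claim~2:} \emph{for every $u\in\Om$, the set $\{z\mid z\not\geq u\}$ has an upper bound.}

\smallskip\noindent
\emph{Proof of Claim~2.} Let $I_1,\dots,I_k$ be distinct ideals without upper bounds, ordered so that $I_i\not\cu I_j$ for $i<j$. Inductively choose $x_i\in I_i$ that lies in none of $I_{i+1},\dots,I_k$ and is below none of $x_1,\dots,x_{i-1}$. These elements form an antichain, so $k\leq r$. Hence a finite-index normal subgroup $\Lambda_0\lhd\Lambda$ preserves every unbounded ideal.

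The down-sets generated by the finitely many $\Lambda_0$--orbits cover $\Om$. By Claim~1, one of them equals $\Om$. Since $\Lambda$ permutes them transitively, they all do. Thus $\Om$ is the only unbounded ideal. Now, $\{z\mid z\not\geq u\}$ is a finite union of chains, each generating an ideal that misses $u$. Each of these chains has an upper bound, and we conclude by Claim~1.
\hfill$\blacksquare$

\smallskip
Form a graph on $\Om$ by joining incomparable elements. The order of $\Om$ induces a total order on the set of components, so the graph is connected by (F1). Let $d$ be its metric. If a set has an upper bound $u$, then all its neighbours lie in $\{z\mid z\not\geq u\}$. By the two claims and induction, every ball has an upper bound. Since $\Om$ has none, $d$ is unbounded.

Define $\delta(x,y)$ to be $d(x,y)$ if $x<y$, to be $-d(x,y)$ if $x>y$, and to be $0$ otherwise. If $x<y<z$, every path from $x$ to $z$ passes within distance $1$ of $y$, so $0\leq d(x,y)+d(y,z)-d(x,z)\leq2$. If $d(x,y)\leq1$, then any $z$ is above both points, below both points, or within distance $2$ of both points. It follows that
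\[|\delta(x,y)+\delta(y,z)+\delta(z,x)|\leq4\]
for all $x,y,z\in\Om$. Thus $g\mapsto\delta(x,gx)$ is an unbounded quasimorphism of $\Lambda$, contradicting (F2).
\end{proof}

\subsection{Halfspaces at infinity.}

\begin{proof}[Proof of Theorem~\ref{D}]
By Lemma~\ref{reduction}, it suffices to rule out an essential action $\G\acts M$ with $1\leq r=\rk M<\infty$. Let $N$ be the Ramsey number $R(3,r+1)$.

\smallskip
{\bf Claim:} \emph{every halfspace $\h$ has three pairwise-disjoint translates.}

\smallskip\noindent
\emph{Proof of Claim.} Suppose not, and fix $o\in M$. By Lemma~\ref{escape}, there are $\h_n\in\G\cdot\h$ disjoint from $\{go\mid|g|\leq n\}$. Let $\Om$ be the $\G$--orbit of the sequence $(\h_n)$ in a non-principal ultrapower of the poset $\G\cdot\h$. An antichain of size $N$ in $\Om$ would yield $N$ pairwise-incomparable translates of $\h$, none containing $o$. Any two of these would be disjoint or transverse, which is impossible by the choice of $N$.

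So $\Om$ has finite width, and it is finite by Lemma~\ref{posets}. The stabiliser of $(\h_n)$ has finite index, hence it is finitely generated, hence it preserves some $\h_n$. But essentiality implies that all halfspaces have infinite orbits.
\hfill$\blacksquare$

\smallskip
Fix a halfspace $\h$ and set $\mc{K}=\G\cdot\{\h,\h^*\}$. Let $Y$ be the closure of the image of $M$ in $\{0,1\}^{\mc{K}}$. The elements of $\mc{K}$ determine clopen subsets of $Y$, with the same inclusions and complements as in $M$. Let $b\mapsto\nu_b\in{\rm Prob}(Y)$ be given by (F3). For $\kk\in\mc{K}$, define
\[A(\kk)=\{b\in G/P\mid\nu_b(\kk)>1/2\}.\]
Up to null sets, this assignment is equivariant, and it preserves inclusion and disjointness. Among three disjoint translates of $\h$, one always has $\nu_b$--measure $\leq1/3$. So $A(\h^*)$ is not null, and similarly $A(\h)$ is not null. As these sets are disjoint, we can apply (F4) to $A(\h)$, obtaining a set $B$.

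The maximal compact subgroups of $G$ are connected and they generate $G$. Hence one of them, say $K$, contains a one-parameter subgroup that does not preserve $B$ modulo null sets. Moving $B$ slightly along it, we obtain essentially distinct sets $B_1,\dots,B_N$ such that $\bigcap B_i$ is not null and $\bigcup B_i$ is not conull. All $B_i$ have the same mass for the $K$--invariant probability measure on $G/P$, so $B_i\setminus B_j$ is not null for $i\neq j$.

These conditions are open for convergence in measure. Thus they also hold for $A(\h_1),\dots,A(\h_N)$, for some $\h_i\in\G\cdot\h$. It follows that no two of the $\h_i$ are nested or disjoint, so any two are transverse or have disjoint complements. For $b\notin\bigcup A(\h_i)$, we have $\nu_b(\h_i^*)\geq1/2$ for all $i$, so no three of the $\h_i^*$ are pairwise disjoint. By the choice of $N$, some $r+1$ of the $\h_i$ are pairwise transverse, a contradiction.
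\end{proof}

\section{Linearisation.}\label{banach}

Let $M$ have rank $1\leq r<\infty$. We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$ depending only on $r$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

\subsection{Cells.}

A \emph{cell} is a set of halfspaces of the form $\HH(x|y)$ with $x\neq y$. The \emph{trace} of a halfspace $\h$ on a finite set $F\cu M$ is $\h\cap F$. It is \emph{nontrivial} if it is neither $\emptyset$ nor $F$.

\begin{lem}\label{cells}
There are $\lesssim|F|$ nontrivial traces on $F$. The halfspaces with a given nontrivial trace form a cell.
\end{lem}
\begin{proof}
Two subsets of $F$ \emph{cross} if they divide $F$ into four nonempty parts. By \cite[Theorem~1.1]{Tom}, a family of subsets of $F$ without $k$ pairwise-crossing members has size $O_k(|F|)$. This applies to traces with $k=r+1$. The second statement follows by adding one point at a time, using the identities
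\[\HH(x|\{y,z\})=\HH(x|m(x,y,z)),\qquad\HH(\{x,z\}|y)=\HH(m(x,y,z)|y).\qedhere\]
\end{proof}

Taking $F$ to be the set of endpoints of $n$ given cells, we see that these can be subdivided into $\lesssim n$ pairwise-disjoint cells.

The first half of the next proof is a version of Haussler's packing lemma \cite{Hau}.

\begin{lem}\label{cutting}
Let $\mu$ be a finitely supported positive measure on $M$, of total mass $|\mu|$. Set $d(\h,\kk)=\mu(\h\triangle\kk)$, and let $\delta>0$. Then the halfspaces $\h$ with $\mu(\h),\mu(\h^*)>\delta$ can be covered by $\lesssim|\mu|/\delta$ pairwise-disjoint cells, each of $d$--diameter $\leq\delta$.
\end{lem}
\begin{proof}
Let $T$ be the support of $\mu$ and set $\eps=\delta/2r$. Among the halfspaces in question, choose a maximal family $\mc{S}$ with pairwise distances $>\eps$.

\smallskip
{\bf Claim:} \emph{we have $|\mc{S}|\lesssim|\mu|/\delta$.}

\smallskip\noindent
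\emph{Proof of Claim.} Let $F_1,F_2$ be independent random subsets of $T$, each containing the points $x\in T$ independently with probability $1-e^{-K\mu(x)/\eps}$. Then $F_i$ misses a set $U$ with probability $e^{-K\mu(U)/\eps}$, and its expected size is $\leq K|\mu|/\eps$.

Fix $\h\in\mc{S}$. With probability $\geq1-2e^{-K}$, the set $F_1$ contains points $x\notin\h$ and $y\in\h$. In this case, every $\kk\in\mc{S}$ with the same trace as $\h$ on $F_1$ lies in $\HH(x|y)$, which is a union of $r$ chains. Along a chain, the measures of members of $\mc{S}$ differ by more than $\eps$. So at most $r(2i+3)$ such $\kk$ satisfy $i\eps<d(\h,\kk)\leq(i+1)\eps$. The probability that some such $\kk\neq\h$ also agrees with $\h$ on $F_2$ is therefore at most $\sum_{i\geq1}r(2i+3)e^{-Ki}$.

Take $K$ large in terms of $r$. Then, with probability $\geq1/2$, the trace of $\h$ on $F_1\cup F_2$ is nontrivial and is shared by no other member of $\mc{S}$. Taking expectations in Lemma~\ref{cells}, we get $|\mc{S}|/2\lesssim|\mu|/\eps$.
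\hfill$\blacksquare$

\smallskip
By maximality of $\mc{S}$ and subdivision, it remains to show that the closed $\eps$--ball $\mc{B}\cu\HH(M)$ around each $\h\in\mc{S}$ lies in a cell of diameter $\leq\delta$. Let $\mc{B}_0\cu\mc{B}$ be a finite subset realising all traces of members of $\mc{B}$ on $T$. Since $\mu(\h),\mu(\h^*)>2\eps$, the members of $\mc{B}_0$ pairwise intersect, and so do their complements. By Helly's lemma, $\mc{B}_0$ lies in a cell. Hence it has at most $r$ minimal and $r$ maximal elements.

Set $T^+=T\cap\bigcap\mc{B}_0$ and $T^-=T\setminus\bigcup\mc{B}_0$. Then $\mu(\h\setminus T^+)\leq r\eps$ and $\mu(\h^*\setminus T^-)\leq r\eps$, so $T^+$ and $T^-$ are nonempty. By Lemma~\ref{cells}, $\HH(T^-|T^+)$ is a cell. It contains $\mc{B}$ and has diameter $\leq2r\eps=\delta$.
\end{proof}

\subsection{The norm.}

Equip $\R^k$ with the Euclidean norm $|\cdot|$. A \emph{step function} is a map $f\colon\HH(M)\to\R^k$ that is constant on each of finitely many disjoint cells and vanishes elsewhere. Let $n(f)$ be the least number of cells required. By subdivision, sums and tuples of step functions are step functions, and
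\begin{equation}\label{subadd}
n(f_1+\dots+f_p)\lesssim\sum_in(f_i),\qquad n((f_1,\dots,f_p))\lesssim\sum_in(f_i),
\end{equation}
with constants independent of $p$. Define:
\[N(f,t)=\min\{n(g)\mid\|f-g\|_\infty\leq t\},\qquad Q(f)=\int_0^\infty tN(f,t)\,dt\asymp\sum_{j\in\Z}4^{-j}N(f,2^{-j}).\]
The quantity $Q$ is finite and homogeneous of degree $2$. It is invariant under $\aut M$ and under the orthogonal group of $\R^k$. Moreover, $Q(f)\geq\frac12\|f\|_\infty^2$.

We will use three further observations. Extend step functions by zero to the sets $\emptyset$ and $M$, and let $\h,\kk$ range over $\HH(M)\cup\{\emptyset,M\}$.
\begin{enumerate}
\item[(a)] If $|f(\h)-f(\kk)|\leq t$ whenever $\mu(\h\triangle\kk)\leq\delta$, then $N(f,t)\lesssim|\mu|/\delta$. This follows from Lemma~\ref{cutting}, because the halfspaces left uncovered there are within $\delta$ of $\emptyset$ or $M$.
\item[(b)] Let $\mu_f$ be the sum of the Dirac masses at the $2n(f)$ endpoints of the cells of $f$. Then $f(\h)=f(\kk)$ unless $\mu_f(\h\triangle\kk)\geq1$.
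\item[(c)] Choose $f^{(j)}$ realising $N(f,2^{-j})$ and set $g_j=f^{(j)}-f^{(j-1)}$. We call the $g_j$ the \emph{layers} of $f$. They vanish for $j\ll0$ and satisfy
\[\|g_j\|_\infty\leq3\cdot2^{-j},\qquad\Big\|f-\sum_{j\leq l}g_j\Big\|_\infty\leq2^{-l},\qquad\sum_j4^{-j}n(g_j)\lesssim Q(f).\]
\end{enumerate}
Let $V$ be the vector space of real-valued step functions.

\begin{lem}\label{norm}
There is an $(\aut M)$--invariant norm on $V$ with $\|f\|^2\asymp Q(f)$.
\end{lem}
\begin{proof}
Take the Minkowski functional of the convex hull of $\{Q\leq1\}$. We need to show that $Q(f)\lesssim1$ for every convex combination $f=\sum a_if_i$ with $Q(f_i)\leq1$.

Let $g_{ij}$ be the layers of $f_i$. Given $l\in\Z$, set
\[g=\sum_i\sum_{j\leq l}a_ig_{ij},\qquad\mu=\sum_i\sum_{j\leq l}6a_i2^{-j}\mu_{g_{ij}}.\]
Then $\|f-g\|_\infty\leq2^{-l}$ by (c), and $|g(\h)-g(\kk)|\leq\mu(\h\triangle\kk)$ by (b). Now (a) gives $N(f,2^{1-l})\lesssim2^l|\mu|$. Hence
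\[Q(f)\lesssim\sum_l2^{-l}\sum_i\sum_{j\leq l}a_i2^{-j}n(g_{ij})\lesssim\sum_ia_i\sum_j4^{-j}n(g_{ij})\lesssim1.\qedhere\]
\end{proof}

\begin{lem}\label{vector}
Let $f=(f_1,\dots,f_k)$ with $f_i\in V$, and set $L=1+\lceil\log_2k\rceil$. Then:
\[L^{-3}\,Q(f)\lesssim\sum_iQ(f_i)\lesssim L^3\,Q(f).\]
\end{lem}
\begin{proof}
We begin with the first inequality. Let $g_{ij}$ be the layers of $f_i$. Set $G_j=(g_{1j},\dots,g_{kj})$, $n_j=\sum_in(g_{ij})$ and $\mu_j=\sum_i\mu_{g_{ij}}$. By (b), we have $|G_j(\h)-G_j(\kk)|^2\leq36\cdot4^{-j}\mu_j(\h\triangle\kk)$. So (a) yields
\[N(G_j,t)\lesssim4^{-j}n_j/t^2.\]
Given $l\in\Z$, we approximate $f$ as follows. Keep the $G_j$ with $j\leq l$. Approximate each $G_j$ with $l<j\leq l+L$ to within $2^{-l}/L$. Discard the rest, which costs at most $\sqrt{k}\,2^{-l-L}\leq2^{-l}$. By~\eqref{subadd}:
\[N(f,2^{1-l})\lesssim\sum_{j\leq l}n_j+L^2\sum_{l<j\leq l+L}4^{l-j}n_j.\]
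Multiplying by $4^{-l}$ and summing over $l$, we get $Q(f)\lesssim L^3\sum_j4^{-j}n_j\lesssim L^3\sum_iQ(f_i)$.

For the second inequality, let $g_j=\sum_{c\in\mc{C}_j}v_{j,c}\one_c$ be the layers of $f$ itself, where $\mc{C}_j$ consists of $n(g_j)$ disjoint cells. Let $e_{ij}$ be the sum over $c\in\mc{C}_j$ of the squares of the $i$--th coordinates of the vectors $v_{j,c}$. Then $\sum_ie_{ij}\leq9\cdot4^{-j}n(g_j)$.

Given $l\in\Z$, we approximate $f_i$ using the $i$--th coordinates of these layers. Keep those with $j\leq l-L$ and discard those with $j>l$. For $l-L<j\leq l$, keep only the cells on which the $i$--th coordinate exceeds $2^{-l}/L$ in absolute value; there are at most $L^24^le_{ij}$ of these. By~\eqref{subadd}:
\[N(f_i,2^{1-l})\lesssim\sum_{j\leq l-L}n(g_j)+L^24^l\sum_{l-L<j\leq l}e_{ij}.\]
Multiplying by $4^{-l}$ and summing over $l$ and $i$, we get
\[\sum_iQ(f_i)\lesssim(k4^{-L}+L^3)\sum_j4^{-j}n(g_j)\lesssim L^3Q(f).\qedhere\]
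\end{proof}

\subsection{The affine action.}

\begin{proof}[Proof of Theorem~\ref{E}]
We start with (1)$\Rightarrow$(3). Let $X$ be the completion of $V$. Since $Q$ is orthogonally invariant, Lemmas~\ref{norm} and~\ref{vector} show that, for all $f\in X^k$ and $U\in{\rm O}(k)$:
\[L^{-6}\sum_i\|f_i\|^2\lesssim\sum_i\|(Uf)_i\|^2\lesssim L^6\sum_i\|f_i\|^2.\]
The Haar average of the middle term is $\mathbb{E}\|\sum_i\gamma_if_i\|^2$, where the $\gamma_i$ are independent standard Gaussians. So the Gaussian type--$2$ and cotype--$2$ constants of $X$, computed on $k$ vectors, are $\lesssim L^3$. For a $k$--dimensional space, $k$ vectors compute these constants up to a universal factor (Tomczak-Jaegermann), and their product bounds the distance to Euclidean space (Kwapie\'n); see \cite[\S13 and \S25]{TJ}. This gives the bound in (3).

Fix $o\in M$ and define:
\[\iota(x)=\one_{\HH(o|x)}-\one_{\HH(x|o)},\qquad\lambda_{\h}(f)=f(\h)+\one_{\h}(o),\qquad g\cdot f=f\circ g^{-1}+\iota(go).\]
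We have $\iota(x)(\h)=\one_{\h}(x)-\one_{\h}(o)$. It follows that the last formula is an affine isometric action of $\aut M$, that $\iota$ is equivariant, that $\lambda_{\h}\circ\iota=\one_{\h}$, and that $\lambda_{g\h}(g\cdot f)=\lambda_{\h}(f)$. The image of $\iota$ is bounded because $Q(\iota(x))\leq1$. Since $\|f\|_\infty\lesssim\|f\|$, the $\lambda_{\h}$ are uniformly Lipschitz and extend to $X$.

Suppose that a group acts essentially on $M$ and fixes $f\in X$. Then $\varphi(\h)=\lambda_{\h}(f)$ is invariant. Approximating $f$ by a step function, we find a finite set $F\ni o$ such that $\varphi<1/2$ on the halfspaces disjoint from $F$, and $\varphi>1/2$ on those containing $F$. Applying Lemma~\ref{escape} to $\h$ and $\h^*$, we see that every halfspace $\h$ has translates of both kinds. This contradiction proves the last statement of the theorem.

By the Maurey--Pisier theorem \cite{MP}, a space as in (3) has type $p$ and cotype $q$ for all $p<2<q$. Thus (3)$\Rightarrow$(2).

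Finally, assume (2), and let $\h_1,\dots,\h_n$ be pairwise transverse. Given $a\in\R^n$, Helly's lemma provides $x,y\in M$ with
\[\sum_ia_i\big(\lambda_{\h_i}(\iota(x))-\lambda_{\h_i}(\iota(y))\big)=\sum_i|a_i|.\]
So the linear parts of the $\lambda_{\h_i}$ span a copy of $\ell^1_n$ in $X^*$, with distortion independent of $n$. Nontrivial type passes to the dual, so $n$ is bounded. This proves (2)$\Rightarrow$(1).
\end{proof}

\begin{rmk}
Combining Theorem~\ref{E} with Lemma~\ref{reduction}, we obtain a second fixed point criterion. Let $\G$ be a finitely generated group whose affine isometric actions on spaces as in Theorem~\ref{E}(3) all have fixed points. Then $\G$ has a finite orbit on every nonempty finite-rank median algebra.
\end{rmk}

\end{document}
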